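\documentclass{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}

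\begin{document}
\title[Rigidity when the rank increases]{Quasi-isometric embeddings of symmetric spaces and lattices: rigidity when the rank increases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that rigidity of quasi-isometric embeddings between higher rank symmetric spaces can survive when the target has larger rank than the domain. For example, if $n\ge3$, then every quasi-isometric embedding of $\Sp(2n,\RR)/\mathrm U(n)$ into $\SL(2n,\RR)/\SO(2n)$ is at a bounded distance from a totally geodesic one, and every quasi-isometric embedding of $\Sp(2n,\ZZ)$ into $\SL(2n,\ZZ)$ is at a bounded distance from a virtual homomorphism. For split simple groups we decide which pairs of unequal ranks are rigid, with two exceptions.
\end{abstract}
\maketitle

\section{Introduction}

Margulis superrigidity describes the homomorphisms from a higher rank lattice to a semisimple Lie group of any rank. Its counterpart in coarse geometry concerns the following maps. All symmetric spaces below are of non-compact type.

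\begin{definition}
A map $f:X\to Y$ of metric spaces is a {\em quasi-isometric embedding} if there are $L\ge1$ and $C\ge0$ such that, for all $x_1,x_2\in X$,
\[L^{-1}d(x_1,x_2)-C\le d(f(x_1),f(x_2))\le L\,d(x_1,x_2)+C.\]
Suppose that $X$ and $Y$ are symmetric spaces and $X$ is irreducible. We call $f$ {\em standard} if it is at a bounded distance from a totally geodesic embedding that is isometric up to rescaling.
\end{definition}

Whether quasi-isometric embeddings of higher rank symmetric spaces are standard is a question raised in \cite{Farb}. Fisher and Whyte \cite{FW} answered it for most irreducible pairs of equal rank, and Nguyen \cite{Ng} treated reducible pairs of equal rank. Their proofs begin with the quasi-flat theorem, which applies only to quasi-flats of top dimension. When the rank increases there are easy non-standard examples, such as graphs of Lipschitz functions in $X\times\RR$. Fisher and Whyte left open whether any rigidity remains in this range \cite[Section 1]{FW}.

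We show that it does, and that the difference of the ranks can be arbitrarily large. The hypothesis involves only the restricted root systems $\Phi$ of $X$ and $\Phi'$ of $Y$. We require $(\Phi,\Phi')$ to be one of
\begin{equation}\label{list}
\begin{gathered}
(C_n,A_{2n-1}),\quad (B_n,D_{n+1})\quad\text{with } n\ge3,\\
(F_4,E_6),\quad (G_2,B_3),\quad (G_2,D_4).
\end{gathered}
\end{equation}

\begin{theorem}\label{main}
Let $X$ and $Y$ be symmetric spaces whose root systems form a pair in \eqref{list}. Then every quasi-isometric embedding $X\to Y$ is standard.
\end{theorem}

The root multiplicities are arbitrary. The theorem covers the spaces of $\Sp(2n,\RR)<\SL(2n,\RR)$, of $\SU(n,n)<\SL(2n,\CC)$ and of $\SO(n,n+1)<\SO(n+1,n+1)$, among others. To our knowledge, no pair with $\rank X<\rank Y$ was known for which quasi-isometric embeddings exist and are all standard.

Cocompact lattices always exist \cite{Borel}, so Theorem \ref{main} is a special case of the next statement.

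\begin{theorem}\label{lattice}
Let $X$ and $Y$ be as in Theorem \ref{main}, let $o\in X$, and let $\Gamma$ be a lattice, uniform or not, in $\mathrm{Isom}(X)^\circ$. For every quasi-isometric embedding $\varphi:\Gamma\to Y$ there is a totally geodesic embedding $F:X\to Y$, isometric up to rescaling, such that $\sup_{\gamma\in\Gamma}d(\varphi(\gamma),F(\gamma o))<\infty$.
\end{theorem}

When the target is also a lattice, this can give an algebraic conclusion.

\begin{corollary}\label{integral}
Let $n\ge3$ and let $\varphi:\Sp(2n,\ZZ)\to\SL(2n,\ZZ)$ be a quasi-isometric embedding. There is $q\in\GL(2n,\QQ)$ such that, on a subgroup of finite index, $\varphi$ is at a bounded distance from the homomorphism $\gamma\mapsto q\gamma q^{-1}$.
\end{corollary}

For split groups the list \eqref{list} is nearly complete.

\begin{theorem}\label{nonrigid}
Let $X$ and $Y$ be the symmetric spaces of split simple real Lie groups, with $2\le\rank X<\rank Y$, and assume that $X$ embeds quasi-isometrically in $Y$. If $(\Phi,\Phi')$ is not in \eqref{list} and is neither $(C_4,E_6)$ nor $(B_7,E_8)$, then some quasi-isometric embedding $X\to Y$ is not standard.
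\end{theorem}

In particular the answer is complete for split pairs with classical target, and Theorem \ref{main} fails for $\Sp(4,\RR)<\SL(4,\RR)$. Our rigidity proof uses that the two members of each pair in \eqref{list} have the same Coxeter number. This is false for the two remaining pairs, which we do not decide.

\begin{question}
Are all quasi-isometric embeddings standard for the split pairs $(C_4,E_6)$ and $(B_7,E_8)$?
\end{question}

We recall the earlier work. Quasi-isometries of higher rank symmetric spaces were classified by Kleiner--Leeb \cite{KL} and Eskin--Farb \cite{EF}. For non-uniform lattices see Eskin \cite{Es}, Dru\c tu \cite{Dr} and the survey \cite{Farb}. Embeddings of non-uniform lattices in equal rank were studied by Fisher--Nguyen \cite{FN} and in \cite{Ng}. Later, Bensaid \cite{Be} proved monotonicity of the rank under coarse embeddings, and Bensaid--Nguyen \cite{BN} constructed further non-standard embeddings in equal rank. Bader--Bensaid--Petyt \cite{BBP} obtained rigidity results for embeddings of right-angled Artin groups.

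Our argument resembles in outline the scheme of \cite{Ng}, which builds on \cite{FW}. There one differentiates the embedding along flats, uses the combinatorics of an irreducible Weyl pattern to constrain the derivative, and then passes from flats to the whole space. Since the quasi-flat theorem is not available, we replace the derivative by a mean drift with respect to an $AN$-invariant measure on a space of embeddings.

Several ideas are borrowed. The use of invariant measures to study coarse embeddings of amenable groups is due to Shalom \cite{Sh}. Averaging over a centralizer while keeping an exponent fixed is taken from Brown--Fisher--Hurtado \cite{BFH}, and our correlation estimate follows Chaika--Eskin \cite{CE}. Obtaining boundary maps from Lyapunov exponents goes back to Margulis \cite{Ma}, and the use of the building at infinity goes back to Mostow \cite{Mo2}.

Section \ref{pattern} contains two algebraic results on pattern preserving maps. In Section \ref{drift} we use them to compute the drift of an arbitrary quasi-isometric embedding. In Section \ref{rigid} we construct a boundary map and prove Theorem \ref{lattice} and Corollary \ref{integral}. Theorem \ref{nonrigid} is proved in Section \ref{flexible}.

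\section{Pattern preserving maps of nilpotent groups}\label{pattern}

We first fix notation. Write $G=\mathrm{Isom}(X)^\circ=NAK$ and $S=NA$. Let $o$ be the point fixed by $K$, and put $|g|=d(o,go)$. Let $\Delta\subset\Phi$ be the set of simple roots and $\fg_\beta$ the root spaces. For $\chi\in\fa^*$ and $a\in A$ we write $\chi(a)=\chi(\log a)$. The corresponding objects for $Y$ carry a prime. Until the end of Section \ref{rigid}, the pair $(\Phi,\Phi')$ is in \eqref{list}.

We use three standard facts \cite[Chapter VI]{Kn}, \cite[Th\'eor\`eme 7.2]{BT}.
\begin{enumerate}
\item[(F1)] The simple root spaces generate $\fn$.
\item[(F2)] If $0\ne y\in\fg_\alpha$ and $\langle\beta,\alpha^\vee\rangle=-k<0$, then $(\ad y)^k$ is injective on $\fg_\beta$. Indeed, $y$ belongs to an $\mathfrak{sl}_2$-triple with middle element $\alpha^\vee$.
\item[(F3)] There is a split simple subalgebra of $\fg$ with Cartan subalgebra $\fa$ and root system $\Phi$.
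\end{enumerate}
Let $e_\beta$, $\beta>0$, be the positive root vectors of a Chevalley basis of this split subalgebra, and let $\fn_0$ be their real span. For $\alpha'\in\Delta'$ let $p_{\alpha'}:\fn'\to\fg'_{\alpha'}$ be the projection along the other root spaces.

The {\em mark} of a simple root is its coefficient in the highest root. The marks add up to $h-1$, where $h$ is the Coxeter number. They are as follows \cite{Bou}.
\[
\begin{array}{ll}
A_n:\ 1,\dots,1 & D_n:\ 1\text{ at the three end nodes, }2\text{ elsewhere}\\
B_n:\ 1,2,\dots,2 & G_2:\ 3\text{ (short)},\ 2\text{ (long)}\\
C_n:\ 2,\dots,2,1 & F_4:\ 2,3,4,2\text{ (long roots first)}
\end{array}
\]
The diagram $E_6$ is a chain with marks $1,2,3,2,1$, with a node of mark $2$ attached to the middle. In each pair of \eqref{list} the two Coxeter numbers are equal and even.

The Dynkin diagram is a tree, so there is a unique partition $\Delta=\Delta_+\sqcup\Delta_-$ into two sets of pairwise non-adjacent nodes, up to order. We let $\Delta_+$ be the set whose total mark is odd. Define $v_\pm\in\fa$ by $\alpha(v_\pm)=1$ for $\alpha\in\Delta_\pm$ and $\alpha(v_\pm)=0$ for $\alpha\in\Delta_\mp$. Define $\Delta'_\pm$ and $v'_\pm$ in the same way.

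The following theorem takes the place of the classification of pattern preserving linear maps in \cite{FW,Ng}.

\begin{theorem}\label{linear}
Let $T:\fa\to\fa'$ be linear, and let $\tau:\fn_0\to\fn'$ be a Lie algebra homomorphism that is non-zero on the highest root vector. Suppose that, for $\alpha\in\Delta$ and $\alpha'\in\Delta'$, we have $p_{\alpha'}\tau(e_\alpha)=0$ unless $\alpha'\circ T=\alpha$. Then $Tv_+=v'_+$ and $Tv_-=v'_-$.
\end{theorem}

\begin{proof}
Both algebras are graded by height, with top height $h-1$, and $\tau$ does not lower the height. The height preserving part of $\tau$ is therefore a homomorphism satisfying the same hypotheses. So we may assume that
\[\tau(e_\alpha)=\sum_{\alpha'\in\Delta',\ \alpha'\circ T=\alpha}y_{\alpha'},\qquad y_{\alpha'}\in\fg'_{\alpha'}.\]
The highest root vector of $\fn_0$ is a multiple of a bracket of $h-1$ simple root vectors. Expanding its image, we find a non-zero bracket of $h-1$ of the $y_{\alpha'}$. This bracket lies in the highest root space of $\fn'$, so each $\alpha'$ occurs in it as many times as its mark. Hence $\pi(\alpha')=\alpha'\circ T$ defines a map $\pi:\Delta'\to\Delta$, all $y_{\alpha'}$ are non-zero, and the first of the following properties holds.
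\begin{enumerate}
\item[(a)] The mark of $\alpha$ is the total mark of $\pi^{-1}(\alpha)$.
\item[(b)] Adjacent nodes have equal or adjacent images.
\item[(c)] If $\Phi'$ is simply laced and a path of three nodes has images $(\alpha,\alpha,\beta)$ or $(\alpha,\beta,\alpha)$ with $\alpha\ne\beta$, then $2\alpha+\beta\in\Phi$.
\end{enumerate}
For (b), if adjacent nodes $\alpha',\beta'$ have distinct images $\alpha,\beta$, then $[\tau e_\alpha,\tau e_\beta]$ has the component $[y_{\alpha'},y_{\beta'}]$, which is non-zero by (F2). For (c), let $y_1,y_2,y_3$ be the vectors along the path. The component of $(\ad\tau e_\alpha)^2\tau e_\beta$ at the sum of the three roots is $[y_1,[y_2,y_3]]$ in the first case and $2[y_1,[y_3,y_2]]$ in the second. Both are non-zero by (F2).

We claim that adjacent nodes have distinct images.

{\it Case 1: $(C_n,A_{2n-1})$.} Exactly two nodes map to $\alpha_1$. If one of them were an interior node, then by (b) it would be the middle of a path with images $(\alpha_1,\alpha_1,\alpha_2)$ or $(\alpha_2,\alpha_1,\alpha_2)$. This contradicts (c), since $n\ge3$. So both ends map to $\alpha_1$. Some node maps to $\alpha_n$, and going from $\alpha_1$ to $\alpha_n$ and back takes all $2n-2$ edges. Hence no edge is collapsed.

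{\it Case 2: $(B_n,D_{n+1})$.} Two adjacent nodes of $D_{n+1}$ have total mark at least $3$, while the marks of $B_n$ are at most $2$.

{\it Case 3: $(F_4,E_6)$.} If an edge is collapsed, connectedness gives a path with images $(\alpha,\alpha,\beta)$, $\alpha\ne\beta$. By (c), $\alpha=\alpha_3$ and $\beta=\alpha_2$. By (a), the path has marks $1,2,3$, its last node is the whole fiber of $\alpha_2$, and the fiber of $\alpha_3$ is completed by the other node of mark $1$. The neighbor of that node must map to $\alpha_1$ or $\alpha_4$. By (b) its image is adjacent to both $\alpha_2$ and $\alpha_3$, which is impossible.

{\it Case 4: $\Phi=G_2$.} Let $\alpha$ be the short and $\beta$ the long simple root, so that $\alpha+2\beta\notin\Phi$. By (a), a collapsed edge has marks $1,2$ and is the whole fiber of $\alpha$. In $D_4$ this gives a path with images $(\beta,\alpha,\beta)$, contrary to (c). In $B_3$ we get $\pi(\alpha_2')=\alpha$ and $\pi(\alpha_3')=\beta$. Then $(\ad\tau e_\beta)^2\tau e_\alpha$ has the component $(\ad y_{\alpha_3'})^2y_{\alpha_2'}$, which is non-zero by (F2). This is again a contradiction.

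The claim follows. Thus $\pi$ maps edges to edges, so it maps the two classes $\Delta'_\pm$ onto the two classes $\Delta_\pm$ in some order. By (a), the class of odd total mark goes to the class of odd total mark. Hence $\alpha'(Tv_\pm)=\pi(\alpha')(v_\pm)=\alpha'(v'_\pm)$ for all $\alpha'\in\Delta'$.
\end{proof}

Our second result will be used once for the drift and once for the boundary map. In \cite[Section 5]{Ng}, products are embedded by using projections to rank one spaces as coordinates. At infinity these projections are the retractions of $N$ onto its simple root groups. If the pattern is irreducible of rank at least two, the retractions have a non-trivial common kernel. We show that a pattern preserving map is equivariant under this kernel.

\begin{lemma}\label{kernel}
Let $M$ and $V$ be second countable Lie groups, possibly discrete. Let $r_i:M\to U_i$ and $r_i':V\to V_i$ be finitely many continuous homomorphic retractions onto closed subgroups, and suppose that the $U_i$ generate $M$. Let $\phi:M\to V$ be a measurable map such that, for every $i$,
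\begin{enumerate}
\item $\phi(n)^{-1}\phi(nu)\in V_i$ for almost every $(n,u)\in M\times U_i$;
\item for each $x\in\ker r_i$, we have $r_i'\phi(xn)=r_i'\phi(n)$ for almost every $n$.
\end{enumerate}
Then for each $x\in\bigcap_i\ker r_i$ the map $n\mapsto\phi(xn)\phi(n)^{-1}$ is almost everywhere constant.
\end{lemma}

\begin{proof}
By (1), for almost every $(n,u)\in M\times U_i$,
\begin{equation}\label{increment}
\phi(n)^{-1}\phi(nu)=(r_i'\phi(n))^{-1}\,r_i'\phi(nu).
\end{equation}
By (2), the right side is unchanged almost everywhere when $n$ is replaced by $xn$. So $\Theta(n)=\phi(xn)\phi(n)^{-1}$ satisfies $\Theta(nu)=\Theta(n)$ for almost every $(n,u)$. The right translations that preserve $\Theta$ modulo null sets form a subgroup of $M$. It contains a conull subset of each $U_i$, hence all of $U_i$, hence all of $M$. By Fubini's theorem $\Theta$ is almost everywhere constant.
\end{proof}

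\section{Drift of quasi-isometric embeddings}\label{drift}

In this section we determine the speed and direction of the image of almost every ray of certain types. Let $\varphi:\Gamma\to Y$ be as in Theorem \ref{lattice}.

By \cite{LMR}, the orbit map $\Gamma\to X$ is a quasi-isometric embedding. Since $\Gamma o$ is uniformly discrete, $\varphi$ is at a bounded distance from a map $\gamma\mapsto f_0(\gamma o)$ with $f_0:\Gamma o\to Y$ Lipschitz. A Lipschitz map from a subset of a metric space to a homogeneous Hadamard manifold has a Lipschitz extension to the whole space \cite{LPS}. So we may assume that $f_0$ is defined and Lipschitz on $X$. After composing with an isometry, $f_0(o)=o'$.

For constants $L$ and $C$, put $\delta(\Gamma g)=2L\,d(go,\Gamma o)+C$. Let $\Omega$ be the set of pairs $\omega=(x,f)$, where $x\in\Gamma\backslash G$ and $f:X\to Y$ is an $L$-Lipschitz map with $f(o)=o'$ and
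\[d(f(g_1o),f(g_2o))\ge L^{-1}d(g_1o,g_2o)-\delta(xg_1)-\delta(xg_2)\qquad(g_1,g_2\in G).\]
We use locally uniform convergence for $f$. By the Arzel\`a--Ascoli theorem, $\Omega\to\Gamma\backslash G$ is proper. Let $\cF$ be the fiber over the trivial coset, regarded as a set of maps. We choose $L$ and $C$ so that $f_0\in\cF$. If $f\in\cF$, $\gamma\in\Gamma$, $g'\in G'$ and $g'f(\gamma o)=o'$, then $g'\circ f\circ\gamma\in\cF$.

The group $S'$ acts simply transitively on $Y$. Define $c(\omega,g)\in S'$ by $c(\omega,g)o'=f(go)$, and put $\omega g=(xg,\,c(\omega,g)^{-1}\circ f\circ g)$. This is a continuous right action of $G$ on $\Omega$. We have $c(\omega,g_1g_2)=c(\omega,g_1)c(\omega g_1,g_2)$ and
\begin{equation}\label{bounds}
L^{-1}|g|-\delta(\omega)-\delta(\omega g)\le|c(\omega,g)|\le L|g|.
\end{equation}
Let $b:S'\to\fa'$ be the homomorphism $b(n\exp w)=w$. Let $Q=\{sv_++tv_-:s,t\ge0\}$. For $v=sv_++tv_-$ we write $v'=sv_+'+tv_-'$.

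\begin{theorem}\label{uniform}
Let $\nu$ be a probability measure on $G$ with a smooth compactly supported density. Let $0\ne v\in Q$, $a=\exp v$ and $\epsilon>0$. Then
\[\lim_{m_0\to\infty}\ \sup_{f\in\cF}\ \nu\big\{g:\ \|b(c(f,ga^{-m}))+mv'\|>\epsilon m\ \text{ for some }m\ge m_0\big\}=0.\]
\end{theorem}

We first prove the corresponding statement for invariant measures. If $\mu$ is an $S$-invariant probability measure on $\Omega$, we define its {\em drift} by
\[T_\mu(v)=\int b(c(\omega,\exp v))\,d\mu(\omega)\qquad(v\in\fa).\]
It is continuous and additive, hence linear.

\begin{proposition}\label{invariant}
For every $S$-invariant probability measure $\mu$ on $\Omega$ and every $v\in Q$, we have $T_\mu(v)=v'$.
\end{proposition}

\begin{proof}
We may assume that $\mu$ is $S$-ergodic. It is then $A$-ergodic by Mautner's lemma. Put $T=T_\mu$. We will construct a homomorphism $\tau$ as in Theorem \ref{linear}.

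Let $\fn_\QQ$ be the rational span of the $e_\beta$ and $N_\QQ=\exp\fn_\QQ$. Let $A_\ZZ$ be the lattice of those $a\in A$ with $\alpha(a)\in\ZZ\log2$ for all $\alpha\in\Delta$. It normalizes $N_\QQ$. The group $N_\QQ A_\ZZ$ is countable, so we may assume that all almost everywhere identities below hold on one conull set invariant under it. We identify $G'$ with $\Ad G'$, so that $c$ is a linear cocycle on $\fg'$.

\smallskip
{\it Step 1: the Lyapunov grading.} We apply the multiplicative ergodic theorem for $\ZZ^r$-actions \cite[Theorem 2.4]{BRW} to $A_\ZZ$. It gives finitely many forms $\chi\in\fa^*$ and a measurable splitting $\fg'=\bigoplus_\chi E_\chi(\omega)$ such that $c(\omega,a)E_\chi(\omega a)=E_\chi(\omega)$ and
\[E_\chi(\omega)\setminus\{0\}=\Big\{y\ne0:\ \tfrac1m\log\|c(\omega,a^m)^{-1}y\|\to-\chi(a)\text{ for all }a\in A_\ZZ\Big\}.\]
The set of forms is an $A$-invariant function of $\omega$, since $A$ is abelian and each $c(\cdot,a)$ is bounded. So it is constant. For the same reason the Birkhoff limit of $b(c(\omega,a^m))/m$ is the constant $T(\log a)$. We call $\chi$ the {\em degree} of the elements of $E_\chi(\omega)$. Let $\Pi_\chi(\omega)$ be the projections of the splitting, and put
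\[c_\chi(\omega,a)=\Pi_\chi(\omega)c(\omega,a)=c(\omega,a)\Pi_\chi(\omega a).\]

Say that a sequence of measurable vector or operator valued functions $B_m$ has {\em rate at most $\lambda$} if $\mu\{\|B_m\|>e^{(\lambda+\epsilon)m}\}\to0$ for every $\epsilon>0$. Such bounds add under products. They are unchanged if $B_m(\omega)$ is replaced by $B_m(\omega s_m)$ with $s_m\in S$. A constant sequence has rate at most $0$, and it vanishes almost everywhere if it has negative rate. The sequence $c_\chi(\omega,a^m)$ has rate at most $\chi(a)$, because it equals $c(\omega',a^{-m})^{-1}\Pi_\chi(\omega')$ at $\omega'=\omega a^m$.

For $y_1,y_2\in\fg'$ we have
\[\Pi_\chi[\Pi_{\psi_1}y_1,\Pi_{\psi_2}y_2]=c_\chi(\omega,a^m)\big[c_{\psi_1}(\omega a^m,a^{-m})y_1,\ c_{\psi_2}(\omega a^m,a^{-m})y_2\big],\]
where the projections are taken at $\omega$. The right side has rate at most $(\chi-\psi_1-\psi_2)(a)$ for every $a\in A_\ZZ$. So it vanishes unless $\chi=\psi_1+\psi_2$, and the splitting is a Lie algebra grading.

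Applying the ergodic theorem to the invariant subspace $\fn'$ shows that $\fn'$ is graded. For $s\in S'$ we have $p_{\alpha'}\circ s=e^{\alpha'(b(s))}p_{\alpha'}$ on $\fn'$. Hence if $y\in E_\chi(\omega)\cap\fn'$ and $p_{\alpha'}y\ne0$, then $-\chi(a)\ge-\alpha'(T\log a)$ for all $a\in A_\ZZ$. Therefore
\begin{equation}\label{simpledegree}
p_{\alpha'}(E_\chi(\omega)\cap\fn')=0\quad\text{unless }\chi=\alpha'\circ T.
\end{equation}

\smallskip
{\it Step 2: a pattern preserving map.} Let $\beta>0$ and $u\in U_\beta=\exp(\QQ e_\beta)$. If $\beta(a)>0$, then $u_m=a^{-m}ua^m$ is bounded, and
\[\Pi_\chi(\omega)c(\omega,u)\Pi_\psi(\omega u)=c_\chi(\omega,a^m)\,c(\omega a^m,u_m)\,c_\psi(\omega ua^m,a^{-m})\]
has rate at most $(\chi-\psi)(a)$. If $\chi-\psi\notin\RR_{\ge0}\beta$, we can choose $a\in A_\ZZ$ with $\beta(a)>0$ that makes this negative. Hence
\begin{equation}\label{blocks}
\Pi_\chi(\omega)c(\omega,u)\Pi_\psi(\omega u)=0\quad\text{unless }\chi-\psi\in\RR_{\ge0}\beta.
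\end{equation}
Order $\fa^*$ by the cone spanned by $\Delta$. By \eqref{blocks}, $c(\omega,s)$ is block triangular for this order when $s\in N_\QQ A_\ZZ$. Its diagonal part
\[z(\omega,s)=\sum_\chi\Pi_\chi(\omega)c(\omega,s)\Pi_\chi(\omega s)\]
is therefore a cocycle, and it agrees with $c$ on $A_\ZZ$. Comparing terms of lowest degree in $c[y_1,y_2]=[cy_1,cy_2]$ shows that $z(\omega,s)$ is an automorphism of $\fg'$. It preserves $\fn'$.

For $n\in N_\QQ$ put $\phi_\omega(n)=c(\omega,n)z(\omega,n)^{-1}$. This is a unipotent automorphism preserving $\fn'$. Its logarithm is $\ad y$ for a nilpotent element $y$ of the minimal parabolic subalgebra that normalizes $\fn'$, so $y\in\fn'$. Thus $\phi_\omega(n)$ lies in the connected subgroup $V<N'$ whose Lie algebra is spanned by the elements of $\fn'$ of positive degree. The cocycle identities give
\begin{align}
\phi_\omega(n_1n_2)&=\phi_\omega(n_1)\,z(\omega,n_1)\,\phi_{\omega n_1}(n_2)\,z(\omega,n_1)^{-1},\label{Ncocycle}\\
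\phi_\omega(ana^{-1})&=c(\omega,a)\,\phi_{\omega a}(n)\,c(\omega,a)^{-1}.\label{Acocycle}
\end{align}

Let $V_\beta<V$ correspond to the degrees in $\RR_{>0}\beta$. By \eqref{blocks} and \eqref{Ncocycle},
\begin{equation}\label{cosets}
\phi_\omega(n)^{-1}\phi_\omega(nu)\in V_\beta\qquad(n\in N_\QQ,\ u\in U_\beta).
\end{equation}
A simple root $\alpha$ spans an extremal ray of the positive cone. So deleting the components off this ray defines homomorphic retractions $r_\alpha:N_\QQ\to U_\alpha$ and $r'_\alpha:V\to V_\alpha$. The normal subgroup $\ker r_\alpha$ is generated by the $U_\beta$ with $\beta\ne\alpha$, and $r'_\alpha$ kills the corresponding $V_\beta$. Hence \eqref{cosets} gives both hypotheses of Lemma \ref{kernel} for the discrete group $N_\QQ$. Since $\phi_\omega(1)=1$, we conclude that
\begin{equation}\label{equivariant}
\phi_\omega(xn)=\phi_\omega(x)\phi_\omega(n)\qquad(x\in[N_\QQ,N_\QQ],\ n\in N_\QQ).
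\end{equation}
Moreover, \eqref{increment} gives
\begin{equation}\label{two}
\phi_\omega(u_1u_2)=\phi_\omega(u_1)\phi_\omega(u_2)\qquad(u_1\in U_\alpha,\ u_2\in U_\beta,\ \alpha\ne\beta\in\Delta).
\end{equation}

\smallskip
{\it Step 3: the commutator subalgebra.} By \eqref{equivariant}, $\phi_\omega$ is a homomorphism on $[N_\QQ,N_\QQ]$. The Malcev correspondence and extension of scalars turn it into a Lie algebra homomorphism $\theta_\omega:[\fn_0,\fn_0]\to\fn'$. Let $\beta>0$ be a root that is not simple. By \eqref{Acocycle},
\[\Pi_\chi(\omega)\theta_\omega(e_\beta)=e^{-m\beta(a)}c_\chi(\omega,a^m)\,\theta_{\omega a^m}(e_\beta),\]
which has rate at most $(\chi-\beta)(a)$ for all $a\in A_\ZZ$. So $\theta_\omega(e_\beta)$ has degree exactly $\beta$.

Now let $\beta$ be the highest root, and suppose that $\theta_\omega(e_\beta)=0$ almost everywhere. Take $u=\exp e_\beta$ and $a\in A_\ZZ$ with $\beta(a)>0$, and put $g_m=a^mua^{-m}$. Then $\phi_\omega(g_m)=1$, so
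\[c(\omega,g_m)=z(\omega,g_m)=\sum_\chi c_\chi(\omega,a^m)\,c(\omega a^m,u)\,c_\chi(\omega a^mu,a^{-m})\]
has rate at most $0$. By the Cartan decomposition, $|g'|$ is comparable to $\log\|\Ad g'\|$. Hence $|c(\omega,g_m)|/m\to0$ in measure. But $|g_m|$ grows linearly, and $\delta(\omega g_m)$ has the same distribution as $\delta(\omega)$. This contradicts \eqref{bounds}. We may therefore fix $\omega$ in our conull set such that $\theta=\theta_\omega$ is non-zero on the highest root vector. Write $\phi=\phi_\omega$.

\smallskip
{\it Step 4: the simple roots.} Let $n\in N_\QQ$ and let $\beta>0$ be a non-simple root. Computing $\phi(n\exp e_\beta)$ by \eqref{equivariant} and by \eqref{Ncocycle} gives
\[\theta(\Ad(n)e_\beta)=\phi(n)\,z(\omega,n)\,\theta_{\omega n}(e_\beta).\]
The components of degree $\beta$ give $\theta(e_\beta)=z(\omega,n)\theta_{\omega n}(e_\beta)$. Thus $\theta\circ\Ad(n)=\phi(n)\circ\theta$. For $\alpha\in\Delta$ write $\phi(\exp e_\alpha)=\exp x_\alpha$. Taking logarithms of unipotent operators, we get
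\begin{equation}\label{bracket1}
[x_\alpha,\theta(e)]=\theta([e_\alpha,e])\qquad(e\in[\fn_0,\fn_0]).
\end{equation}

So the elements $(e_\alpha,x_\alpha)$ of $\fn_0\times\fn'$ lie in the normalizer $\mathfrak l$ of the graph $\mathfrak d$ of $\theta$. For $u_1,u_2$ as in \eqref{two}, the identity $u_1u_2=[u_1,u_2]u_2u_1$, together with \eqref{equivariant} and \eqref{two}, gives $[\phi(u_1),\phi(u_2)]=\phi([u_1,u_2])$. Hence the elements $\exp(e_\alpha,x_\alpha)$ commute in the simply connected nilpotent group $\exp\mathfrak l/\exp\mathfrak d$. Their logarithms then commute modulo $\mathfrak d$, that is,
\begin{equation}\label{bracket2}
[x_\alpha,x_\beta]=\theta([e_\alpha,e_\beta])\qquad(\alpha\ne\beta\in\Delta).
\end{equation}

The degrees occurring in $x_\alpha$ lie in $\RR_{>0}\alpha$, and $\theta$ preserves degrees. So \eqref{bracket1} and \eqref{bracket2} remain true when each $x_\alpha$ is replaced by its component of degree $\alpha$. Sending $e_\alpha$ to this component extends $\theta$ to a homomorphism $\tau:\fn_0\to\fn'$. By \eqref{simpledegree}, Theorem \ref{linear} applies, and $Tv_\pm=v'_\pm$.
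\end{proof}

We now pass from invariant measures to individual embeddings.

\begin{proof}[Proof of Theorem \ref{uniform}]
Write $S=N_v\rtimes Z$, where $Z$ is the centralizer of $a$ in $S$ and $N_v$ corresponds to the roots that are positive on $v$. The function $B(\omega)=b(c(\omega,a^{-1}))$ is bounded and continuous.

Let $\mathcal M$ be the set of probability measures on $\Omega$ that are invariant under $a$ and $N_v$ and project to the Haar measure of $\Gamma\backslash G$. We claim that
\begin{equation}\label{mean}
\int B\,d\mu=-v'\qquad(\mu\in\mathcal M).
\end{equation}
The set $\mathcal M$ is compact, convex and $Z$-invariant. For $z\in Z$ we have
\[B(\omega z)-B(\omega)=b(c(\omega a^{-1},z))-b(c(\omega,z)),\]
so the action of $Z$ on $\mathcal M$ preserves $\int B\,d\mu$. Since $Z$ is amenable, each non-empty level set of this integral contains an $S$-invariant measure. Now \eqref{mean} follows from Proposition \ref{invariant}.

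Choose a countable dense subset of $C_0(\Omega)$ consisting of functions $\psi$ that are uniformly Lipschitz along $G$-orbits; such functions are obtained by convolution. Choose also countable dense sets of elements $u\in N_v$ and of functions $\psi_0\in C_0(\Gamma\backslash G)$. We call the following countably many numbers the {\em defects} of a probability measure $\sigma$ on $\Omega$:
\[\int(\psi(\omega u)-\psi(\omega))\,d\sigma,\qquad\int(\psi(\omega a)-\psi(\omega))\,d\sigma,\qquad\int\psi_0\,d\sigma-\int_{\Gamma\backslash G}\psi_0.\]
A sequence of measures along which every defect tends to $0$ is tight, and its limit points lie in $\mathcal M$. By \eqref{mean}, there are therefore finitely many defects and a number $\epsilon_1>0$ such that $\|\int B\,d\sigma+v'\|<\epsilon/2$ whenever these defects are at most $\epsilon_1$ in absolute value.

For $\omega\in\cF$ and $g\in G$, let $\sigma_m$ be the average of the Dirac masses at $\omega ga^{-k}$, $0\le k<m$. Then
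\[b(c(\omega,ga^{-m}))=b(c(\omega,g))+m\int B\,d\sigma_m,\]
and the first term is uniformly bounded on the support of $\nu$. It remains to prove the following for each single defect: the $\nu$-probability that its absolute value at $\sigma_m$ exceeds $\epsilon_1$ for some $m\ge m_0$ tends to $0$ as $m_0\to\infty$, uniformly in $\omega\in\cF$.

Defects of the second kind are $O(1/m)$. Those of the third kind do not depend on $\omega\in\cF$, and they tend to $0$ for almost every $g$ by the ergodic theorems of Moore and Birkhoff. A defect of the first kind equals $\frac1m\sum_{k<m}\Psi_k(g)$, where
\[\Psi_k(g)=\psi(\omega gu_ka^{-k})-\psi(\omega ga^{-k}),\qquad u_k=a^{-k}ua^k.\]
The element $u_k$ is at distance $O(e^{-\kappa k})$ from the identity, for some $\kappa>0$. Let $p$ be the density of $\nu$. For $j\le k$, a change of variables gives
\[\int\Psi_j\Psi_k\,d\nu=\int\big(\Psi_j(gu_k^{-1})p(gu_k^{-1})-\Psi_j(g)p(g)\big)\,\psi(\omega ga^{-k})\,dg.\]
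Since $u_k^{-1}a^{-j}=a^{-j}u_{k-j}^{-1}$, this is $O(e^{-\kappa(k-j)})$, uniformly in $\omega$. So the defect of $\sigma_m$ has second moment $O(1/m)$. By Chebyshev's inequality, the probability that it exceeds $\epsilon_1/2$ in absolute value at some square $m=l^2$ with $l\ge l_0$ is $O(1/l_0)$. Between $l^2$ and $(l+1)^2$ the defect changes by $O(1/l)$. This proves the required bound.
\end{proof}

\section{Embeddings of symmetric spaces and lattices}\label{rigid}

In this section we prove Theorem \ref{lattice}. The drift yields a measurable boundary map. We apply Lemma \ref{kernel} to show that this map is equivariant under a homomorphism. The uniformity in Theorem \ref{uniform} then gives the bounded distance.

The first lemma is a special case of Kaimanovich's criterion for regular sequences \cite{Ka}. We include a proof because we need the last assertion.

\begin{lemma}\label{tracking}
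Let $0\ne v\in Q$. Let $s_m\in S'$ satisfy $|s_0|\le R$, $|s_m^{-1}s_{m+1}|\le R$ and $b(s_m)=-mv'+o(m)$. Then there is $n\in N'$ with $d(s_mo',n\exp(-mv')o')=o(m)$.

If $v'$ is regular, there is $\epsilon>0$, depending only on $v'$, with the following property. If $\|b(s_m)+mv'\|\le\epsilon m$ for all $m\ge m_0$, then $n$ lies in a compact set depending only on $v'$, $R$ and $m_0$.
\end{lemma}

\begin{proof}
We regard $S'$ as a group of upper triangular $d\times d$ matrices. A product of unipotent upper triangular matrices $1+B_k$ has norm at most $(1+\sum\|B_k\|)^d$.

Decompose $S'=N'_{v'}\rtimes Z'$ as in the preceding proof, and write $s_m=n_m\exp(-mv')z_m$. The elements $z_m^{-1}z_{m+1}$ are bounded and $b(z_m)=o(m)$. The increments of the unipotent part of $z_m$ are conjugates of bounded elements by $\exp b(z_m)$, so they have norm $e^{o(m)}$. Hence $\|z_m^{\pm1}\|=e^{o(m)}$.

Similarly, $n_k^{-1}n_{k+1}$ is the conjugate of a bounded element of $N'_{v'}$ by $\exp(-kv')z_k$. So for some $\kappa>0$ and all $k\ge m$,
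\[\|\exp(mv')\,n_k^{-1}n_{k+1}\exp(-mv')-1\|\le e^{-\kappa(k-m)+o(k)}.\]
It follows that $n_k$ converges to some $n$, and that $\exp(mv')n_m^{-1}n\exp(-mv')$ has norm $e^{o(m)}$. This gives the first assertion.

If $v'$ is regular, then $z_k=\exp(b(s_k)+kv')$. For small $\epsilon$ we get $\|n_k^{-1}n_{k+1}-1\|\le C_1e^{-\kappa k/2}$ for all $k$, where $C_1$ depends only on $v'$, $R$ and $m_0$. This bounds $n$.
\end{proof}

Let $\cB$ be the set of chambers of $\partial X$, with its smooth measure class. Let $\eta_\infty$ be the chamber fixed by $N$, and let $\eta_0$ be the opposite chamber in the boundary of the flat $Ao$. The group $N$ acts simply transitively on the conull set $N\eta_0$ of chambers opposite to $\eta_\infty$.

Let $W_\pm$ be the subgroup of the Weyl group $W$ generated by the commuting reflections in $\Delta_\pm$. Its longest element $w_\pm$ has length $|\Delta_\pm|$. We call two chambers {\em $\pm$-related} if their relative position lies in $W_\pm$. The opposition involution preserves the marks, so it preserves $\Delta_+$ and $\Delta_-$. Therefore $g_1\eta_0$ and $g_2\eta_0$ are $\pm$-related exactly when the two rays $g_i\exp(-tv_\mp)o$ are asymptotic.

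We fix a measure $\nu$ as in Theorem \ref{uniform}.

\begin{proposition}\label{boundary}
For every $f\in\cF$ there are a conull set $\cB_f\subset\cB$ and a measurable map $\xi_f:\cB_f\to\cB'$ with the following properties.
\begin{enumerate}
\item For each sign, $\pm$-related chambers of $\cB_f$ have $\pm$-related images.
\item If $f_1=g'\circ f\circ\gamma\in\cF$ with $g'\in G'$ and $\gamma\in\Gamma$, then $\xi_{f_1}=g'\circ\xi_f\circ\gamma$.
\item For each $\eta'\in\cB'$, the chamber $\xi_f(\eta)$ is opposite to $\eta'$ for almost every $\eta$.
\item There is a compact set $\cK\subset N'$, independent of $f$, with $\nu\{g:\xi_f(g\eta_0)\in\cK\eta_0'\}\ge3/4$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\cB_f$ consist of the chambers $g\eta_0$ such that, for every rational combination $v\in Q$ of $v_+$ and $v_-$, there is $g'_v\in G'$ with
\[d\big(f(g\exp(-tv)o),\ g'_v\exp(-tv')o'\big)=o(t)\qquad(t\to+\infty).\]
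Since $f$ is Lipschitz, this condition does not depend on the representative $g$. Theorem \ref{uniform} holds for every smooth compactly supported density. Together with Lemma \ref{tracking}, it shows that the condition holds for almost every $g\in G$, with $g'_v\in N'$.

Fix $g\eta_0\in\cB_f$. The Euclidean cone over the Tits boundary of $Y$ is the complete metric space of asymptote classes of constant speed rays, with distance $\lim d(r_1(t),r_2(t))/t$. Let $\zeta(v)$ be the class of $g'_v\exp(-tv')o'$. The map $\zeta$ is $L$-Lipschitz, so it extends to $Q$. By continuity, $\zeta(v)$ has the type of $-v'$ for all $v\in Q$. In particular the interior of $Q$ is mapped to regular points. The connected components of the regular set are the open Weyl cones. Hence $\zeta(Q)$ lies in the closed cone over a unique chamber, which we call $\xi_f(g\eta_0)$.

The map $\xi_f$ is measurable, since it is determined by the visual limit of $f(g\exp(-m(v_++v_-))o)$. Two $\pm$-related chambers have the same point $\zeta(v_\mp)$, which gives (1). Property (2) follows from the definition.

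Since $g'_v\in N'$ for almost every $g$, property (3) holds for $\eta'=\eta'_\infty$. The general case follows by applying this to $k\circ f$ with $k\in K'$, because $K'$ is transitive on $\cB'$. Property (4) follows from the uniformity in Theorem \ref{uniform} and the second part of Lemma \ref{tracking}, with $v=v_++v_-$.
\end{proof}

The map $f$ is not assumed to have any symmetry. Nevertheless its boundary map has all the symmetries of $X$. Let $\widetilde G$ be the universal cover of $G$.

\begin{proposition}\label{symmetry}
For every $f\in\cF$ there is a continuous homomorphism $\rho:\widetilde G\to G'$ such that, for each $g\in\widetilde G$, we have $\xi_f\circ g=\rho(g)\circ\xi_f$ almost everywhere.
\end{proposition}

\begin{proof}
Write $\xi=\xi_f$ and put
\[J=\{(g,g')\in G\times G':\ \xi\circ g=g'\circ\xi\text{ almost everywhere}\}.\]
This is a subgroup. It is closed, because $g\mapsto\xi\circ g$ is continuous for convergence in measure.

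Call $g\in G$ {\em good} if all chambers $gw\eta_\infty$, $w\in W$, lie in $\cB_f$ and $\xi(g\eta_\infty)$ is opposite to $\xi(g\eta_0)$. By Proposition \ref{boundary}(3) and Fubini's theorem, almost every $g$ is good. So almost every $g$ has the property that $gn$ is good for almost every $n\in N$. We claim that for such $g$, the projection of $J$ to $G$ contains $g[N,N]g^{-1}$.

To prove the claim, replace $\xi$ by $k\circ\xi\circ g$ for a suitable $k\in K'$. We may then assume that $g=1$ and $\xi(\eta_\infty)=\eta'_\infty$. For good $n\in N$, define $\phi(n)\in N'$ by
\[\xi(n\eta_0)=\phi(n)\eta_0'.\]
Let $U_\pm=\exp\bigoplus_{\alpha\in\Delta_\pm}\fg_\alpha$. Let $r_\pm:N\to U_\pm$ be the retractions that kill all other root spaces, and define $U'_\pm$ and $r'_\pm$ likewise. By (F1), $U_+$ and $U_-$ generate $N$. We check the hypotheses of Lemma \ref{kernel}.

For $n,u\in N$, the chambers $n\eta_0$ and $nu\eta_0$ are $\pm$-related exactly when $u\in U_\pm$, and the same holds in $\cB'$. So hypothesis (1) follows from Proposition \ref{boundary}(1).

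For hypothesis (2) we use the equality of the Coxeter numbers. Since $h$ is even, the longest element of $W$ equals $(w_+w_-)^{h/2}=(w_-w_+)^{h/2}$ and has length $h|\Delta|/2$ \cite[Chapter V, \S6]{Bou}. The same holds in $W'$, with the same $h$. Let $w_{(i)}$ be the product of the first $i$ factors of $w_+w_-w_+\cdots$, and let $n$ be good. The chambers
\[\xi(nw_{(i)}\eta_\infty),\qquad 0\le i\le h,\]
run from $\eta'_\infty$ to the opposite chamber $\phi(n)\eta_0'$. Consecutive ones are alternately $+$-related and $-$-related. Their gallery distances are thus alternately at most $|\Delta'_+|$ and $|\Delta'_-|$. These bounds add up to $h|\Delta'|/2$, which is the gallery distance between opposite chambers.

Hence the relative positions are exactly $w'_+,w'_-,w'_+,\dots$, and the chambers lie in this order on a minimal gallery. A minimal gallery is determined by its ends and its type. It follows that
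\[\xi(nw_+\eta_\infty)=\phi(n)w'_+\eta'_\infty.\]
The stabilizer of $w_+\eta_\infty$ in $N$ is the normal subgroup $\ker r_+$, and likewise in $N'$. So for good $n$, the element $r'_+\phi(n)$ depends only on $r_+(n)$. The same argument works for the other sign. This proves hypothesis (2).

By Lemma \ref{kernel}, for each $x\in\ker r_+\cap\ker r_-=[N,N]$ there is $x'\in N'$ with $\phi(xn)=x'\phi(n)$ for almost every $n$. Since $N\eta_0$ is conull, $(x,x')\in J$. The claim is proved.

A surjective homomorphism of second countable Lie groups is a submersion. So the projection of the Lie algebra of $J$ to $\fg$ contains $\Ad(g)[\fn,\fn]$ for almost every $g$, hence for every $g$. These subspaces span a non-zero ideal of the simple algebra $\fg$. Thus the projection is onto, and it has a homomorphic section by Levi's theorem. Integrating the section gives $\rho$.
\end{proof}

The last ingredient is a variant of Furstenberg's lemma on measures on flag manifolds. Let $\cP$ be the set of probability measures $\lambda$ on $\cB'$ with $\lambda(k\cK\eta'_0)\ge3/4$ for every $k\in K'$.

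\begin{lemma}\label{proper}
The set $\{g'\in G':g'\cP\cap\cP\ne\varnothing\}$ is bounded.
\end{lemma}

\begin{proof}
Suppose not. The set $\cP$ is $K'$-invariant. By the Cartan decomposition, there are elements $a_j=\exp(-y_j)$, with $y_j$ in the closed positive chamber, such that $a_j\cP\cap\cP\ne\varnothing$ and $\alpha'(y_j)\to\infty$ for some $\alpha'\in\Delta'$.

Choose $k\in K'$ with $k\eta'_\infty=\eta'_0$. Then $k\cK\eta_0'$ is a compact set of chambers opposite to $\eta_0'$. A measure in $a_j\cP\cap\cP$ gives mass at least $3/4$ to this set and to $a_j\cK\eta'_0$. So there are $n_j\in\cK$ with $a_jn_ja_j^{-1}\eta_0'\in k\cK\eta_0'$.

A subsequence of $a_jn_ja_j^{-1}$ converges to an element $n\in N'$ whose logarithm involves only roots with zero coefficient at $\alpha'$. Such an element fixes a vertex of $\eta_0'$. So $n\eta_0'$ is not opposite to $\eta_0'$, although it lies in $k\cK\eta'_0$. This is a contradiction.
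\end{proof}

\begin{proof}[Proof of Theorem \ref{lattice}]
For $f\in\cF$, let $\lambda_f$ be the image of $\nu$ under $g\mapsto\xi_f(g\eta_0)$. Parts (2) and (4) of Proposition \ref{boundary}, applied to the maps $k^{-1}\circ f$, show that $\lambda_f\in\cP$.

Let $\rho$ be given by Proposition \ref{symmetry} for $f_0$. Let $\gamma\in\Gamma$, let $\tilde\gamma\in\widetilde G$ be a lift, and put $s_\gamma=c(f_0,\gamma)$. The map $f_\gamma=s_\gamma^{-1}\circ f_0\circ\gamma$ lies in $\cF$, and almost everywhere
\[\xi_{f_\gamma}=s_\gamma^{-1}\circ\xi_{f_0}\circ\gamma=s_\gamma^{-1}\rho(\tilde\gamma)\circ\xi_{f_0}.\]
So $s_\gamma^{-1}\rho(\tilde\gamma)$ takes $\lambda_{f_0}$ to $\lambda_{f_\gamma}$. By Lemma \ref{proper} these elements form a bounded set. Since $s_\gamma o'=f_0(\gamma o)$, we obtain
\begin{equation}\label{close}
\sup_{\gamma\in\Gamma}d(\varphi(\gamma),\rho(\tilde\gamma)o')<\infty.
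\end{equation}

In particular $\rho$ is non-trivial, so its differential is injective. By the Karpelevich--Mostow theorem \cite{Mo1}, a Cartan involution of a semisimple subalgebra of $\fg'$ extends to a Cartan involution of $\fg'$. Hence there is a $\rho$-equivariant totally geodesic embedding $F:X\to Y$. It is isometric up to rescaling because $X$ is irreducible. Finally, $d(F(\gamma o),\rho(\tilde\gamma)o')=d(F(o),o')$ for all $\gamma$, and the theorem follows from \eqref{close}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{integral}]
Let $\Gamma=\Sp(2n,\ZZ)$. Its finite center plays no role. By \cite{LMR}, the composition of $\varphi$ with an orbit map of $\SL(2n,\ZZ)$ is a quasi-isometric embedding, so \eqref{close} applies. Every non-trivial representation of $\mathfrak{sp}(2n,\RR)$ on $\RR^{2n}$ is conjugate to the natural one. Hence there is $q\in\GL(2n,\RR)$ such that the elements $\varphi(\gamma)^{-1}q\gamma q^{-1}$ form a bounded subset of $\SL(2n,\RR)$.

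The lattices $\gamma^{-1}q^{-1}\ZZ^{2n}=\gamma^{-1}q^{-1}\varphi(\gamma)\ZZ^{2n}$ therefore form a bounded family. So the $\Gamma$-orbit of each non-zero $x\in q^{-1}\ZZ^{2n}$ stays away from $0$.

We claim that such an $x$ is a multiple of a rational vector. Otherwise the smallest rational subspace $R$ containing $x$ has dimension at least $2$. The symplectic matrices $g$ for which $gR$ projects onto each of the $n$ symplectic coordinate planes form a non-empty Zariski open set. This set contains some $\gamma\in\Gamma$, and each of the $n$ planar components of $\gamma x$ then has rationally independent coordinates. By the Euclidean algorithm, the subgroup $\SL(2,\ZZ)^n$ moves $\gamma x$ arbitrarily close to $0$. This contradiction proves the claim.

Applying the claim to the columns of $q^{-1}$ and to their sum shows that $q$ is a scalar multiple of a rational matrix. We may take $q$ rational. On the finite index subgroup $\Gamma\cap q^{-1}\SL(2n,\ZZ)q$, the bounded integral matrices $\varphi(\gamma)^{-1}q\gamma q^{-1}$ take only finitely many values.
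\end{proof}

\section{Non-rigid quasi-isometric embeddings}\label{flexible}

In this section $\fg$ and $\fg'$ are arbitrary split simple Lie algebras, $\fs=\fa\oplus\fn$, and $e$ is a highest root vector of $\fg$. We combine two constructions from \cite{FW}, namely $AN$-maps and graphs of Lipschitz functions.

\begin{lemma}\label{AN}
Let $\tau$ be a homomorphism from $\fs$ to a real semisimple Lie algebra $\fg_1$, such that $\ad\tau(\fa)$ is diagonalizable over $\RR$ and $\tau(e)\ne0$. Then $\tau$ induces a quasi-isometric embedding of $X$ into the symmetric space of $\fg_1$.
\end{lemma}

\begin{proof}
Every non-zero ideal of $\fs$ contains $e$, so $\tau$ is injective. Choose an Iwasawa decomposition of $\fg_1$ with $\tau(\fa)\subset\fa_1$, ordered so that $\tau(\fn)\subset\fn_1$. In both groups, the length of $\exp(x)\exp(v)$, with $x$ in the nilpotent and $v$ in the abelian part, is comparable to $\log(1+\|x\|)+\|v\|$ up to an additive constant; see \cite[Section 2]{FW}. The lemma follows.
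\end{proof}

\begin{lemma}\label{levi}
Let $Y_1$ be the symmetric space of the semisimple part of a proper Levi subalgebra of $\fg'$. If there is a quasi-isometric embedding $f:X\to Y_1$, then there is a non-standard one $X\to Y$.
\end{lemma}

\begin{proof}
The space $Y$ contains a totally geodesic copy of $Y_1\times\RR$, and $x\mapsto(f(x),d(o,x))$ is a quasi-isometric embedding into it. A geodesic of $Y$ that stays near $Y_1\times\RR$ is parallel to a geodesic of $Y_1\times\RR$, whose last coordinate is affine. Along a geodesic through $o$, the last coordinate of our map is $|t|$. This is not at a bounded distance from an affine function.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonrigid}]
Suppose that all quasi-isometric embeddings $X\to Y$ are standard. Since one exists, $\fg$ is a subalgebra of $\fg'$. By Lemmas \ref{AN} and \ref{levi}, no homomorphism $\tau$ as in Lemma \ref{AN} takes values in the semisimple part of a proper Levi subalgebra of $\fg'$. In particular, no proper Levi subalgebra contains a copy of $\fg$.

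Let $d$ be the least dimension of a non-trivial $\fg$-module. On such a module, $e$ has rank $1$ in types $A_n$ and $C_n$ (including $B_2=C_2$), rank $2$ in types $B_n$ ($n\ge3$), $D_n$ ($n\ge4$) and $G_2$, and rank at least $6$ in the other types. If $\fg'$ is classical, let $E$ be its natural module.

{\it Case 1: $\fg'=\mathfrak{sl}(E)$.} Then $\dim E=d$, since otherwise $\fg\subset\mathfrak{sl}(d,\RR)$ lies in a proper Levi subalgebra. Let $E_1\subset E$ be the $\fs$-invariant hyperplane spanned by all weight spaces except the lowest. If $e$ has rank at least $2$, it acts non-trivially on $E_1$. The traceless part of this action is then an excluded homomorphism $\tau$. So $\fg$ has type $A$ or $C$, and the rank condition leaves $(C_n,A_{2n-1})$.

For $n=2$, apply the same construction to the five-dimensional module of $\fg\cong\mathfrak{so}(2,3)$. We get a homomorphism $\tau:\fs\to\mathfrak{sl}(4,\RR)$ as in Lemma \ref{AN}, and $\tau(\fa)$ contains an element with eigenvalues $3,-1,-1,-1$. The induced embedding maps some geodesic to a geodesic of this type. In any representation of $\mathfrak{sp}(4,\RR)$, the eigenvalues of an element of $\fa$ are symmetric about $0$. So this embedding is not standard, and $n\ge3$.

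{\it Case 2: $\fg'$ has type $B_m$ or $C_m$ with $m\ge3$, or $D_m$ with $m\ge4$.} A proper Levi subalgebra contains $\mathfrak{sl}(m,\RR)$, so $m<d$ and $\dim E<2d$. Hence $E$ has exactly one non-trivial irreducible summand, and the invariant form is non-degenerate on it. By Weyl's dimension formula, the non-trivial self-dual irreducible modules of dimension less than $2d$ are, up to automorphisms:
\begin{itemize}
\item the natural modules of $\mathfrak{sp}(2n)$ and of $\mathfrak{so}(k)$, $k\ge5$;
\item the spin modules of $\mathfrak{so}(7)$ and $\mathfrak{so}(9)$, which are orthogonal;
\item the smallest modules of $G_2$, $F_4$, $E_7$ and $E_8$.
\end{itemize}

In types $F_4$, $E_7$ and $E_8$, let $\ell$ be the highest weight line of the summand, which is isotropic. Since $e$ has rank at least $3$, it acts non-trivially on $\ell^\perp/\ell$. The action of $\fs$ on $\ell^\perp/\ell$ is an excluded homomorphism.

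In the other types, if $\fg'$ is symplectic then $\fg=\mathfrak{sp}(2n,\RR)$ with $n<m$, and this lies in a proper Levi subalgebra. So $\fg'$ is orthogonal, and $\fg$ is the split $\mathfrak{so}(k)$, or $G_2\subset\mathfrak{so}(k)$ with $k=7$. It lies in a proper Levi subalgebra unless $\dim E\le k+1$. The rank condition leaves $(B_n,D_{n+1})$ with $n\ge3$, $(G_2,B_3)$ and $(G_2,D_4)$.

{\it Case 3: $\fg'$ is exceptional.} The table lists the types of simple subalgebras with $2\le\rank\fg<\rank\fg'$, according to Dynkin \cite{Dy}, and some proper Levi subalgebras.
\[
\begin{array}{c|l|l}
\fg'&\text{types of }\fg&\text{Levi types}\\ \hline
F_4&A_{\le3},\ B_{\le3},\ C_3,\ G_2&B_3,\ C_3\\
E_6&A_{\le5},\ B_{\le4},\ C_{\le4},\ D_{\le5},\ G_2,\ F_4&A_5,\ D_5\\
E_7&A_{\le6},\ B_{\le5},\ C_{\le4},\ D_{\le6},\ G_2,\ F_4,\ E_6&A_6,\ D_6,\ E_6\\
E_8&A_{\le7},\ B_{\le7},\ C_{\le4},\ D_{\le7},\ G_2,\ F_4,\ E_6,\ E_7&A_7,\ D_7,\ E_7
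\end{array}
\]
Besides the inclusions given by subdiagrams, the split forms satisfy $A_3,G_2\subset B_3$, $B_n\subset D_{n+1}$, $C_3\subset A_5$ and $C_4,F_4\subset E_6$. These place $\fg$ in a proper Levi subalgebra in all cases except $(F_4,E_6)$, $(C_4,E_6)$ and $(B_7,E_8)$.

Thus $(\Phi,\Phi')$ is in \eqref{list} or is one of the two excluded pairs.
\end{proof}

\end{document}
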